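# The branching law for L-packets of Arthur type of p-adic orthogonal and unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which pairs of L-packets of Arthur type of $p$-adic orthogonal or unitary groups carry a Bessel functional. The answer is the relevance condition of Gan, Gross and Prasad with one explicit correction term. As applications, we disprove their conjecture for A-packets on the split group $\mathrm{SO}_{10}\times\mathrm{SO}_9$, and we obtain the equal-rank Fourier–Jacobi law for unitary groups.

## 1. Introduction

### 1.1. Setting

Let $F$ be a finite extension of $\mathbb Q_p$, and let $E$ be $F$ or a quadratic extension of $F$. Write $G(V)$ for the full isometry group of a quadratic ($E=F$) or Hermitian ($E\ne F$) space $V$.

Fix a nondegenerate line $D$. We consider pairs $(V,W)$ such that $V$ is Witt equivalent to $W\oplus D$. Either space may be the larger one. Such a pair has a Bessel subgroup $H$ with a character $\vartheta$ [GGP1, §12]. For finite-length representations $\Pi$ of $G(V)$ and $\Sigma$ of $G(W)$, put
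$$m(\Pi,\Sigma)=\dim\operatorname{Hom}_H(\Pi\otimes\Sigma^{\rm MVW},\vartheta).$$
Here MVW is the usual covariant involution, which sends an irreducible representation to its contragredient. If $V=W\oplus D$ and $\pi,\sigma$ are irreducible, then $m(\pi,\sigma)=\dim\operatorname{Hom}_{G(W)}(\pi,\sigma)$. Applying MVW to both factors shows that the roles of $V$ and $W$ are symmetric. A pair is *distinguished* if $m\ne0$.

Let $\nu=|\det|_E$. Let $S_a$ and $[a]$ be the $a$-dimensional irreducible representations of the Deligne and the Arthur $\mathrm{SL}_2$ respectively. We identify tempered representations of the Weil–Deligne group $WD_E$ with irreducible tempered representations of the groups $\mathrm{GL}_k(E)$. The letter $\delta$ always denotes an irreducible tempered representation $\rho S_a$ of $WD_E$, that is, a discrete series. Thus $\delta\otimes S_2=\rho S_{a+1}+\rho S_{a-1}$. We write $\tau^*$ for the conjugate dual, and "self-dual" means $\tau^*\simeq\tau$. The symbol $\le$ denotes containment with multiplicities.

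Write an L-parameter as $\phi=\bigoplus_{y\in\mathbb R}\phi_y\nu^y$ with each $\phi_y$ tempered. An irreducible $\pi$ with parameter $\phi$ is the Langlands quotient of a standard module $I(\pi)$. This module is induced from the $\phi_y\nu^y$ with $y>0$ and a tempered representation $\pi_0$ with parameter $\phi_0$.

The L-parameter attached to an A-parameter $\psi=\bigoplus_{i\ge0}M_i\boxtimes[i+1]$ has
$$\phi_y=\phi_{-y}=M_{2y}+M_{2y+2}+\cdots\qquad(y\in\tfrac12\mathbb Z_{\ge0}).$$
We say that such a $\phi$, and the members of its **L-packet**, are *of Arthur type*.

The relevance of two A-parameters $\psi,\psi'$ [GGP2, §3] is equivalent to
$$\phi_y\le\phi'_{y-1/2}\quad\text{and}\quad\phi'_y\le\phi_{y-1/2}\qquad\text{for all }y\ge\tfrac12.$$
Indeed, the summand $M_i^-$ of [GGP2] is forced to be $\phi_{i/2}-\phi'_{(i+1)/2}$, and symmetrically for $\psi'$.

### 1.2. Previous results

The branching law for generic parameters is due to Waldspurger, Mœglin–Waldspurger, Beuzart-Plessis and Gan–Ichino [Wa, MW, BP, GI2]. Haan [H] treated a non-generic parameter of $\mathrm U_3$ against tempered parameters of $\mathrm U_2$. Gan, Gross and Prasad then made two general conjectures [GGP2, Conjectures 6.1 and 7.1].

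**(I)** A pair of L-packets of Arthur type has a distinguished member if and only if $(\psi,\psi')$ is relevant. That member is unique and is given by root numbers.

**(II)** A distinguished pair of representations lying in A-packets also lies in the A-packets of *some* relevant pair of A-parameters.

The analogue for general linear groups was proved by Gurevich [Gu] in one direction and by Chan [Cha] in full.

For classical groups, the strongest result I know is that of Chen, Chong and Wang [CCW]. They prove that relevance is sufficient in (I). They prove that it is necessary when the Deligne $\mathrm{SL}_2$ acts trivially, and in some further cases. For some inner forms they assume expected properties of A-packets. They also show by examples that relevance is not always necessary, and suggest restricting to split groups or weakening relevance. The correct criterion in (I), and the general case of (II), were left open.

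### 1.3. New results

Let $\phi$ be of Arthur type, attached to $\psi$. Call $\delta$ **critical** for $\phi$ if it is self-dual with the same sign as $\phi$ and $\delta\boxtimes[1]\not\le\psi$. The last condition says that $\delta$ has the same multiplicity in $\phi_0$ and $\phi_1$.

**Definition.** Let $\phi'$ be any L-parameter, and let $\xi$ be the positive part of the virtual representation $\phi_1-\phi'_{1/2}$. Write $\phi\preceq\phi'$ if:

* **(S1)** $\phi_y\le\phi'_{y-1/2}$ for all $y\ge\frac32$;
* **(S2)** $\xi$ is multiplicity-free and all its irreducible summands are critical for $\phi$;
* **(S3)** $\phi_{1/2}+\xi\otimes S_2\le\phi'_0$.

Relevance means that $\phi\preceq\phi'$ and $\phi'\preceq\phi$ both hold with $\xi=0$.

**Theorem A.** *Let $\pi,\sigma$ be irreducible representations of $G(V),G(W)$ whose L-parameters $\phi,\phi'$ are of Arthur type. Then*
$$m(\pi,\sigma)=\begin{cases}m(\pi_0,\sigma_0)&\text{if }\phi\preceq\phi'\text{ and }\phi'\preceq\phi,\\0&\text{otherwise.}\end{cases}$$
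*Thus the Vogan L-packet has a distinguished member if and only if both conditions hold. That member is unique, up to twisting both factors by $\det$ when $E=F$. It is given by the root-number recipe of* [GGP1].

The criterion is the same for special orthogonal groups. By Frobenius reciprocity, a pair for those groups is distinguished exactly when some pair above it is distinguished.

We deduce Theorem A from a stronger one-sided statement.

**Theorem B.** *Let $\pi$ be of Arthur type with parameter $\phi$, and let $\sigma$ be any irreducible representation, with parameter $\phi'$. Then $m(\pi,I(\sigma))$ equals $m(\pi_0,\sigma_0)$ if $\phi\preceq\phi'$, and is zero otherwise.*

In particular, this computes $m(\pi,\sigma)$ whenever $\phi'$ is generic. Haan's case is $\psi=\chi\boxtimes[2]+\mu\boxtimes[1]$, with characters $\chi,\mu$ and $\phi'$ tempered. There the condition reads $\chi\le\phi'$.

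**Theorem C.** *Conjecture (II) is false for the split group $\mathrm{SO}_{10}\times\mathrm{SO}_9$ over every $p$-adic field.*

In particular, restricting to split groups does not make relevance necessary in (I). Theorem D in §8 is the Fourier–Jacobi analogue of Theorem A for unitary groups of equal rank. We do not treat archimedean fields, or members of an A-packet outside its L-packet.

The proofs of Theorems A, B and D use no properties of A-packets. The Mackey theory follows [MW], and its use with Speh representations follows [Cha]. The use of root numbers to discard constituents in §4 also appears in [CCW]. The correction term $\xi$ comes from the reducibility criterion in §5.

## 2. Preliminaries

### 2.1. Results used

We use the standard theory of $\mathrm{GL}_k$ [BZ, Ze], the Langlands classification, second adjunction, Casselman's criterion and Tadić's formula. For $\mathrm O_{2n}$, see [BJ] and [MT, §15]. We also use the following three inputs.

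**(L) The local Langlands correspondence** [Ar, Mok, KMSW, Mœ, AG, CZ1].

* If $\tau$ and $T$ are irreducible tempered, then $\tau\rtimes T$ is multiplicity-free. Its summands have parameter $\tau+\tau^*+\phi_T$, and every representation with that parameter arises in this way.
* The representation $\delta\rtimes T$ has length two if $\delta$ is self-dual with the sign of $\phi_T$ and $\delta\not\le\phi_T$. Otherwise it is irreducible.
* All composition factors of a standard module have the same infinitesimal parameter.
* A standard module is irreducible if its adjoint L-function is regular at $1$ [MW, §2], [GI2, §9].

**(T) Tempered branching.** For irreducible representations, $m\le1$ [AGRS], [GGP1, §15]. The last two sentences of Theorem A hold for tempered parameters, and a distinguished member always exists [Wa, BP], [AG, §5].

We need one consequence of the recipe. Fix $V$, a tempered $\sigma$, and a self-dual $\delta\le\phi_\sigma$ with the sign of $\phi_\sigma$. Then
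$$\epsilon(\tfrac12,\phi_T\otimes\delta^\vee)\,b(T)^{\dim\delta}\tag{1}$$
is the same for all irreducible tempered $T$ of $G(V)$ with $m(T,\sigma)\ne0$. Here $b(T)=T(-1)$ if $E=F$. If $E\ne F$, then $b(T)=1$ and the additive character is trivial on $F$. The reason is that, up to a constant, (1) is a value of the component-group character attached to $\sigma$.

**(E) Ext vanishing** [Ch, Theorem 1.1]. If $V=W\oplus D$ and $\pi,\sigma$ are irreducible tempered, then $\operatorname{Ext}^i_{G(W)}(\pi,\sigma)=0$ for $i>0$.

### 2.2. Segments

A *segment* is an essentially square-integrable representation $[l,r]_\rho=\delta\nu^{(l+r)/2}$. For an irreducible $\omega$ of $\mathrm{GL}_k(E)$, put $\deg\omega=k$. Its *exponent* $e(\omega)$ is the real number such that $\omega\nu^{-e(\omega)}$ has unitary central character. Its *height* is $h(\omega)=k\,e(\omega)$. Powers denote repeated parabolic induction.

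If $I(\pi)=\Delta_1\times\dots\times\Delta_r\rtimes\pi_0$, we call the $\Delta_i$ the segments of $\pi$, and the $e(\Delta_i)>0$ its exponents. Deleting the segments of exponent greater than $y$ gives an irreducible representation $\pi_{\le y}$. It is of Arthur type if $\pi$ is.

A self-dual $\delta$ is *good at $y\in\frac12\mathbb Z$* if its sign is $(-1)^{2y}$ times the sign of $\phi$, and *bad at $y$* otherwise. If $\phi$ is of Arthur type, bad summands of $\phi_y$ have even multiplicity.

If $\rho S_a\nu^x$ and $\rho S_{a'}\nu^{x'}$ are linked and $x>x'$, then
$$x-x'\in1+\tfrac12|a-a'|+\mathbb Z_{\ge0}.\tag{2}$$
So the only linked pairs whose exponents differ by at most $1$ are the pairs $(\delta\nu^x,\delta\nu^{x-1})$.

Let $u_b(\delta)=L(\delta\nu^{(b-1)/2},\dots,\delta\nu^{(1-b)/2})$ be the unitary Speh representation. Products of unitary irreducible representations are irreducible. In the Grothendieck group,
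$$u_2(\delta)=\delta\nu^{1/2}\times\delta\nu^{-1/2}-\delta\otimes S_2.\tag{3}$$
By (2), the product $\delta\nu^{1/2}\times\delta\nu^{-1/2}\times\delta\nu^{\pm1/2}$ has length two. Hence $u_2(\delta)\times\delta\nu^{\pm1/2}$ is irreducible, and its two factors commute.

Write $\delta=[-c,c]_\rho$ and apply the Leibniz rule to (3). The composition factors of the twisted Bernstein–Zelevinsky derivatives $\nu^{1/2}u_2(\delta)^{(j)}$ occur in the products $[i,c+1]_\rho\times\delta$ with $1-c\le i\le c+2$. Thus:

> **(D)** The highest twisted derivative of $u_2(\delta)$ is $\delta$. All composition factors of the other twisted derivatives have positive exponent.

### 2.3. Four lemmas

Put $\|\pi\|^2=\sum_i\deg(\Delta_i)e(\Delta_i)^2$, and similarly for general linear groups.

**Lemma 1.** *Let $\omega=L(\Gamma_1,\dots,\Gamma_k)$. Every composition factor of $\omega\rtimes\pi$ has squared norm at most $\|\omega\|^2+\|\pi\|^2$. The factors attaining this bound are obtained as follows. For each $\Gamma_i$ of nonzero exponent, add to the segments of $\pi$ whichever of $\Gamma_i,\Gamma_i^*$ has positive exponent. Replace $\pi_0$ by any irreducible summand of $(\prod_{e(\Gamma_i)=0}\Gamma_i)\rtimes\pi_0$.*

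*Proof.* The composition factors of a standard module other than its Langlands quotient have smaller norm [BW, XI.2.13]. Expand $\omega$ and $\pi$ in standard modules, and use $\Gamma\rtimes\Pi=\Gamma^*\rtimes\Pi$ in the Grothendieck group. ∎

Let $J(\Pi)$ be the sum, over $k\ge0$, of the semisimplified Jacquet modules of $\Pi$ for the *opposite* parabolics with Levi subgroup $\mathrm{GL}_k\times G(V')$. These functors are right adjoint to $\rtimes$. We call the irreducible constituents $\omega\otimes X$ of $J(\Pi)$ its *terms*. Tadić's formula reads
$$J([l,r]_\rho\rtimes\Pi)=\sum_{l-1\le i\le j\le r}\ \sum_{\omega\otimes X\le J(\Pi)}\big([l,i]_\rho\times[j+1,r]_\rho^*\times\omega\big)\otimes\big([i+1,j]_\rho\rtimes X\big).\tag{4}$$

**Lemma 2.** *Let $I=\Delta_1\times\dots\times\Delta_r\rtimes T$ be a standard module, and let $\omega\otimes X$ be a term of $J(I)$.*

*(a) If $r=0$, then $h(\omega)\le0$. If equality holds, then $\omega$ and $X$ are tempered and $\phi_T=\omega+\omega^*+\phi_X$.*

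*(b) If $y>0$ and all $e(\Delta_i)\le y$, then $h(\omega)\le y\deg\omega$. The terms with equality add up to*
$$\sum_S\Big(\prod_{i\in S}\Delta_i\Big)\otimes\Big(\prod_{i\notin S}\Delta_i\rtimes T\Big),$$
*where $S$ runs over the subsets of $\{i:e(\Delta_i)=y\}$. Consequently every composition factor of $I$ has exponents at most $y$, and its segments of exponent $y$ form a sub-multiset of those of $I$.*

*(c) We have $h(\omega)\le\sum_i h(\Delta_i)$. The terms with equality add up to $\sum(\Delta_1\times\dots\times\Delta_r\times\omega_0)\otimes X$, summed over the terms $\omega_0\otimes X$ of $J(T)$ of height zero.*

*Proof.* Let $x=(l+r)/2\ge0$ in (4). A nonempty $[l,i]$ has exponent at most $x$, with equality only if $i=r$. A nonempty $[j+1,r]^*$ has exponent at most $-x$, with equality only if $j=l-1$. If $x>0$ and $i<r$, then also $h([l,i])<h([l,r])$.

For (a), embed $T$ in a representation induced from discrete series, and use Casselman's strict inequality. Parts (b) and (c) then follow by iterating (4). ∎

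**Lemma 3.** *Let $\pi$ have exponents at most $y$, where $y\ge1$, and let $\delta$ have multiplicity $t$ in $\phi_y$. Assume $t\delta\le\phi_{y-1}$ if $y>1$, and $t(\delta+\delta^*)\le\phi_0$ if $y=1$. Then $\pi$ is a quotient of $(u_2(\delta)\nu^{y-1/2})^t\rtimes I'$, where $I'$ is a standard module formed from the remaining Langlands data.*

*Proof.* By (2), and by (L) if $y=1$, the module $I(\pi)$ is a quotient of $(\delta\nu^y)^t\times(\delta\nu^{y-1})^t\rtimes I'$. By Lemma 1, the map onto $\pi$ factors through the Langlands quotient of the general linear factor. That quotient is $(u_2(\delta)\nu^{y-1/2})^t$. ∎

**Lemma 4.** *Let $\pi$ be of Arthur type with exponents at most $1$. Then $\pi$ is unitary. If $y\in\{\frac12,1\}$ and $k(\delta+\delta^*)\le\phi_y$, then $\pi$ is a summand of $u_{2y+1}(\delta)^k\rtimes\pi^\flat$, with $\pi^\flat$ in the L-packet attached to $\psi-k(\delta+\delta^*)\boxtimes[2y+1]$. For $y=\frac12$ we have $\pi_0^\flat=\pi_0$.*

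*Proof.* Lemma 1 and (L) give the second assertion with "subquotient" in place of "summand". By induction it suffices to prove unitarity when $\phi_1$ and $\phi_{1/2}$ are multiplicity-free sums of good summands.

Consider $I_s=\phi_1\nu^s\times\phi_{1/2}\nu^{s/2}\rtimes\pi_0$. By (L), $I_0$ is irreducible. For $0<s<1$, (2) and the signs show that the parameter of $I_s$ has linked summands only when $s=\frac12$. These are the pairs $\delta\nu^{\pm1/2}$ with $\delta\le\phi_1$. Each such $\delta$ occurs once and has the sign of $\phi$, so it contributes no pole at $1$ to the adjoint L-function.

Thus $I_s$ is irreducible and Hermitian for $0\le s<1$. So $\pi$ lies at the end of a complementary series, and is unitary. ∎

## 3. Mackey theory

For an irreducible $\tau$ of $\mathrm{GL}_k(E)$, let $\mathcal D(\tau)$ be the set of composition factors of the $\nu^{1/2}\tau^{(j)}$ with $0\le j<k$. Put $g(\tau)=1$ if $\tau$ is generic, and $g(\tau)=0$ otherwise. Everything in this section also holds with the two arguments of $m$ exchanged.

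**Proposition 5.** *Let $\Pi,\Sigma$ have finite length, and let $\sigma,\sigma_1$ be irreducible.*

*(a) We have $m(\tau\rtimes\Pi,\Sigma)\ge g(\tau)\,m(\Pi,\Sigma)$. If the inequality is strict, then $J(\Sigma)$ has a term $\omega\otimes X$ with $\omega\in\mathcal D(\tau)$ and $m(\Pi,X)\ne0$.*

*(b) If $m(\Pi,\sigma_1)\ne0$ and $\sigma$ is a quotient of $\nu^{1/2}\tau\rtimes\sigma_1$, then $m(\tau\rtimes\Pi,\sigma)\ne0$.*

*(c) If $\sigma_1$ is tempered, $m(\Pi,\sigma_1)\ne0$ and $\sigma\subset\delta\rtimes\sigma_1$, then $m(u_2(\delta)\rtimes\Pi,\sigma)\ne0$.*

*Proof.* First suppose that $\tau\rtimes\Pi$ is a representation of $G(W\oplus D)$. Its restriction to $G(W)$ has a filtration whose subquotients, from top to bottom, are
$$Q_j=\nu^{1/2}\tau^{(j)}\rtimes\Pi^{[j]}\qquad(0\le j\le k).$$
See [MW, §1], [GGP1, §15] or [Ch, §3]. The closed orbit gives $Q_0$, with $\Pi^{[0]}$ the restriction of $\Pi$; we put $Q_0=0$ if that orbit is empty. The other pieces come from the open orbit and the Bernstein–Zelevinsky filtration. There $\Pi^{[j]}$ is compactly induced from $\Pi$ and the generic character of a Bessel subgroup.

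Put $\Sigma^\dagger=(\Sigma^{\rm MVW})^\vee$. It has the same composition factors as $\Sigma$. By Frobenius reciprocity, $\dim\operatorname{Hom}(\Pi^{[j]},X^\dagger)=m(\Pi,X)$.

The piece $Q_k$ contributes at most $g(\tau)m(\Pi,\Sigma)$. If $\operatorname{Hom}(Q_j,\Sigma^\dagger)\ne0$ for some $j<k$, apply second adjunction and take an irreducible quotient of the image. This gives the term required in (a).

For the inequality in (a), let $\tau$ be generic and put $d=m(\Pi,\Sigma)$. Twist $\tau$ by the universal unramified character, with values in $B=\mathbb C[z^{\pm1}]$. Let $M$ be the $B$-module of $G(W)$-coinvariants of $(\tau_B\rtimes\Pi)\otimes\Sigma^{\rm MVW}$.

For $j<k$, compute the homology of $Q_{j,B}\otimes\Sigma^{\rm MVW}$ on the Levi subgroup. A central uniformizer of $\mathrm{GL}_{k-j}$ acts trivially on this homology. On the coefficients it acts as $z^{k-j}$ times an operator satisfying a polynomial equation over $\mathbb C$. So a nonzero element of $B$ kills the homology. The bottom piece has coinvariants $B^d$. Hence $B^d$ embeds in $M$, with cokernel killed by a nonzero element of $B$. Therefore $M$ modulo torsion is free of rank $d$, and every fibre of $M$ has dimension at least $d$.

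Part (b) holds because $Q_0$ maps onto $\sigma$. In (c), the lowest nonzero piece is $\delta\rtimes\Pi^{[j]}$, and it maps onto $\sigma$. The higher pieces have no extensions with $\sigma$, by second adjunction: (D) and Lemma 2(a) show that the central characters differ. So the map extends.

It remains to treat arbitrary dimensions. *Padding* means applying $\kappa\rtimes-$, where $\kappa$ is a product of unramified unitary characters in general position. Padding preserves irreducibility and temperedness of the representations involved, and commutes with the inductions above. By (4), the terms of $J(\kappa\rtimes\Sigma)$ whose first factor does not involve these characters or their duals are the $\omega\otimes(\kappa\rtimes X)$. So it suffices to show that padding does not change $m$.

By the case of (a) already proved, $m$ is unchanged if the smaller space is padded until its dimension exceeds that of the other by one. Hence any shorter padding of the smaller space also leaves $m$ unchanged. To add one character on the larger side, first pad the smaller side past it, then add the character, then remove the first padding. ∎

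**Corollary 6.**

*(a) Suppose that all composition factors of $\Sigma$ have exponents at most $y$, where $y\ge0$. If $\Delta$ is a segment with $e(\Delta)>y-\frac12$, then $m(\Delta\rtimes\Pi,\Sigma)=m(\Pi,\Sigma)$.*

*(b)* (Mœglin–Waldspurger) *We have $m(I(\pi),I(\sigma))=m(\pi_0,\sigma_0)$.*

*(c) For $y\ge\frac12$ we have $m(\pi,I(\sigma))\le m(\pi_{\le y},I(\sigma_{\le y-1/2}))$. The right side does not decrease if segments of exponent $y$ are deleted from $\pi_{\le y}$.*

*(d) Let $\Sigma$ and $y$ be as in (a), and let $t\ge1$. If $m((u_2(\delta)\nu^y)^t\rtimes\Pi,\Sigma)\ne0$, then $J(\Sigma)$ has a term $(\delta\nu^y)^t\otimes X$ with $m(\Pi,X)\ne0$.*

*Proof.* The members of $\mathcal D(\Delta)$ have exponent at least $e(\Delta)+\frac12$. So (a) follows from Proposition 5(a) and Lemma 2. Part (d) follows in the same way from (D).

For (b), repeatedly use (a) to delete a segment whose exponent is largest among both sides.

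For (c), note that $\pi$ is a quotient of $\Delta\rtimes\pi'$ when $\pi'$ is obtained by deleting a segment $\Delta$ of largest exponent. Delete segments as in (b) until all exponents are at most $y$. Then (a) lets us delete the segments of $\sigma$ of exponent greater than $y-\frac12$. After that, it lets us delete any segments of $\pi_{\le y}$ of exponent $y$. ∎

## 4. Exponent one half

In this section $\pi$ is of Arthur type with exponents at most $\frac12$. The representation $\sigma$ is tempered with parameter $\phi'$, and $m(\pi_0,\sigma)=1$.

**Lemma 7.** *Let $X$ be a composition factor of $I(\pi)$. Its segments are those of $(\phi_{1/2}-r)\nu^{1/2}$ for some self-dual $r\le\phi_{1/2}$, and $X_0$ has parameter $\phi_0+r\otimes S_2$. If $m(X,\sigma)\ne0$, then every self-dual $\delta\le\phi'$ has even multiplicity $r_\delta$ in $r$.*

*Proof.* Write $\lambda$ for the infinitesimal parameter. By (L), the exponents of $X$ lie in $\frac12\mathbb Z$. Lemma 2(b) therefore gives $r\le\phi_{1/2}$, and
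$$\lambda(\phi_{X_0})=\lambda(\phi_0)+\lambda(r)\nu^{1/2}+\lambda(r^*)\nu^{-1/2}.$$
The infinitesimal parameter of a tempered parameter determines it, and is invariant under $\rho\nu^x\mapsto\rho\nu^{-x}$ for unitary $\rho$. Hence $r=r^*$ and $\phi_{X_0}=\phi_0+r\otimes S_2$.

In $r\otimes S_2$, the summands that are bad at $0$ have even multiplicity. Descending induction on $a$ shows that $r_\delta$ is even whenever $\delta=\rho S_a$ is bad at $\frac12$.

Now let $\delta$ be good at $\frac12$, so that it has the sign of $\phi'$. By Corollary 6(b), $m(X_0,\sigma)\ne0$. Pad $\pi_0$ by a $\kappa$ of degree $\dim r$. We compare (1) for $X_0$ and for $\kappa\rtimes\pi_0$.

For any $Z$, the root number $\epsilon(Z+Z^*)$ equals $\det Z(-1)$ if $E=F$, and equals $1$ otherwise. For self-dual tempered $Z$, the formula $\epsilon(\rho S_a)=\epsilon(\rho)^a\det(-\mathrm{Fr}\mid\rho^{I_E})^{a-1}$ gives
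$$\epsilon(Z\otimes S_2)=(-1)^{\dim Z^{WD_E}}\,\epsilon(Z+Z^*).$$
Apply this to $Z=r\otimes\delta^\vee$, for which $\dim Z^{WD_E}=r_\delta$. If $E\ne F$, the ratio of the two values of (1) is $(-1)^{r_\delta}$.

If $E=F$, there is an extra factor $\det\delta(-1)^{\dim r}\det r(-1)^{\dim\delta}$. Its first part cancels against the contribution of $\kappa$. Its second part cancels because $X$ and $\pi$ have the same central character, so that $b(X_0)=\det r(-1)\,b(\pi_0)$. The ratio is again $(-1)^{r_\delta}$. By (T), $r_\delta$ is even. ∎

**Proposition 8.** *We have $m(\pi,\sigma)\ne0$ if and only if $\phi_{1/2}\le\phi'$.*

*Proof of necessity.* Suppose that $m(\pi,\sigma)\ne0$, and that $\delta$ has multiplicities $t>n$ in $\phi_{1/2}$ and $\phi'$ respectively. By Corollary 6(c), we may assume that $\phi_{1/2}$ involves only $\delta$ and $\delta^*$. If $\delta$ is good at $\frac12$, we may also assume $t=n+1$.

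Write $\phi_{1/2}=k(\delta+\delta^*)+\varepsilon\delta$, where $\varepsilon\in\{0,1\}$, and $\varepsilon=0$ unless $\delta$ is good. Let $\pi_1$ have tempered part $\pi_0$ and $\varepsilon$ segments $\delta\nu^{1/2}$. By Lemma 4, $\pi$ is a summand of $u_2(\delta)^k\rtimes\pi_1$. Corollary 6(d) and Lemma 2(a) give a tempered $\sigma_1$ with parameter $\phi'-k(\delta+\delta^*)$ and $m(\pi_1,\sigma_1)\ne0$. Since $t>n$, we must have $\varepsilon=1$ and $\delta\not\le\phi_{\sigma_1}$. Also $m(\pi_0,\sigma_1)=1$.

Consider the exact sequence
$$0\to\pi_1\to I^-\to K\to0,\qquad I^-=\delta\nu^{-1/2}\rtimes\pi_0.$$
By Lemmas 7 and 2(b), all composition factors of $K$ are tempered. The set $\mathcal D(\delta\nu^{-1/2})$ consists of $\delta$ and segments of positive exponent. So Proposition 5(a) and Lemma 2(a) give $m(I^-,\sigma_1)=1$.

By (L), $\delta\rtimes\sigma_1$ has two summands. By Corollary 6(a), $m(\pi_0,\delta\rtimes\sigma_1)=1$. So one summand $\sigma^-$ has $m(\pi_0,\sigma^-)=0$, and therefore $m(\pi_1,\sigma^-)=0$. But $m(I^-,\sigma^-)\ne0$ by Proposition 5(b). Thus $m(K,\sigma^-)\ne0$, and
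$$m(K,\sigma_1)=m(K,\delta\rtimes\sigma_1)\ne0.$$
After padding, (E) gives $m(I^-,\sigma_1)=m(K,\sigma_1)+m(\pi_1,\sigma_1)\ge2$. This is a contradiction.

*Proof of sufficiency.* We use induction on $\dim\phi_{1/2}$. Choose $\delta\le\phi_{1/2}$, with multiplicity $t$, and put $\Delta=\delta\nu^{1/2}$. Let $A$ be the product of all segments of $\pi$ equal to $\delta\nu^{1/2}$ or $\delta^*\nu^{1/2}$. Let $\pi^\circ$ be obtained by deleting them.

We first find a composition factor $X$ of $A\rtimes\pi^\circ$ with $m(X,\sigma)\ne0$ and $r_\delta=0$.

If $\delta=\delta^*$ and $t=1$, induction and Proposition 5(a) give $m(A\rtimes\pi^\circ,\sigma)\ne0$. Any distinguished composition factor has $r_\delta=0$ by Lemma 7.

Otherwise $\delta+\delta^*\le\phi_{1/2}\le\phi'$. Delete one copy each of $\delta\nu^{1/2}$ and $\delta^*\nu^{1/2}$ to get $\pi^\flat$. Write $\sigma\subset\delta\rtimes\sigma_1$. Then $m(\pi_0,\sigma_1)=1$ by Corollary 6(a), so $m(\pi^\flat,\sigma_1)\ne0$ by induction. By Proposition 5(c), some irreducible summand $X$ of the unitary representation $u_2(\delta)\rtimes\pi^\flat$ has $m(X,\sigma)\ne0$. It is a composition factor of $A\rtimes\pi^\circ$.

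Let $t^\flat$ be the number of segments $\Delta$ of $\pi^\flat$. The representation $u_2(\delta)$ commutes with $\Delta$ and is a quotient of $\Delta\times\delta\nu^{-1/2}$. Hence $X$ is a quotient of $\Delta^{t^\flat+1}\rtimes Y$ for some $Y$. By Lemma 2(b), $X$ has at least $t^\flat+1$ segments $\Delta$. If $\delta\ne\delta^*$, this says $r_\delta=0$. If $\delta=\delta^*$, it says $r_\delta\le1$, and Lemma 7 gives $r_\delta=0$.

Since $r=r^*$, all segments of $A$ occur in $X$. So both $J(X)$ and $J(\pi)$ have a term with first factor $A$. By (4) and Lemma 2(b), $J(A\rtimes\pi^\circ)$ has exactly one such term. Therefore $X=\pi$. ∎

## 5. A reducibility criterion

Let $\pi$ be of Arthur type with exponents at most $1$. Let $\delta\le\phi_1$ be self-dual, and put $\Delta=\delta\nu$. Since $\delta\le\phi_0$, the representation $\delta\rtimes\pi_0$ is irreducible. Define two irreducible representations:

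* $\pi^+$ has the same segments as $\pi$, and tempered part $\delta\rtimes\pi_0$;
* $\pi^-$ has tempered part $\pi_0$, and one segment $\Delta$ of $\pi$ is replaced by the segments of $(\delta\otimes S_2)\nu^{1/2}$.

**Proposition 9.** *If $\delta$ is critical, then $\delta\rtimes\pi=\pi^+\oplus\pi^-$. Otherwise $\delta\rtimes\pi=\pi^+$.*

*Proof.* Let $A$ and $A^-$ be the products of the segments of $\pi$ and $\pi^-$. By (2), both are irreducible and generic. They have the same height $N$. Write $A=\Delta^t\times A'$, where $A'$ has no factor $\Delta$, and write $t=2k+\varepsilon$ with $\varepsilon\in\{0,1\}$. Put $u=u_3(\delta)$ and $v=L(\Delta,\delta)=u_2(\delta)\nu^{1/2}$.

**Step 1: there are only two possibilities.** By (2), $\delta\times A$ has exactly two composition factors: the Langlands quotient of $A\times\delta$, and $A^-$. Thus $\delta\times A\rtimes\pi_0$ has a two-step filtration whose pieces are quotients of $I(\pi^+)$ and $I(\pi^-)$. Its quotient $\delta\rtimes\pi$ is semisimple by Lemma 4, and contains $\pi^+$ by Lemma 1. So $\delta\rtimes\pi$ is $\pi^+$ or $\pi^+\oplus\pi^-$.

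**Step 2: the non-critical case.** By Lemma 4, $\pi$ is a summand of $u^k\rtimes\pi^\flat$, where $\pi^\flat$ has $\varepsilon$ segments $\Delta$. The representation $\delta$ is still non-critical for $\pi^\flat$. We claim that $\delta\rtimes\pi^\flat$ is irreducible.

If $\varepsilon=0$, then $\delta\rtimes\pi_0^\flat$ is irreducible by (L). So $\delta\rtimes\pi^\flat$ is a semisimple quotient of the standard module $A'\rtimes(\delta\rtimes\pi_0^\flat)$, and is irreducible.

If $\varepsilon=1$, then $\delta$ is good at $1$, so it occurs at least twice in the parameter of $\pi_0^\flat$. By Lemma 3, $\pi^\flat$ is a quotient of $v\times A'\rtimes T$ with $T$ tempered. Since $\delta$ commutes with $v$ and with $A'$, the representation $\delta\rtimes\pi^\flat$ is a quotient of $\Delta\times A'\rtimes(\delta^2\rtimes T)$. Every irreducible quotient of the latter has a segment $\Delta$, whereas $(\pi^\flat)^-$ has none. Step 1 now proves the claim.

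We pass from $\pi^\flat$ to $\pi$ by a first-order deformation. Let $\tilde\delta$ be $\delta\nu^s$ over $\mathbb C[s]/(s^2)$. For any $Y$ there is an exact sequence
$$\mathcal E(Y):\qquad0\to s\tilde\delta\rtimes Y\to\tilde\delta\rtimes Y\to\delta\rtimes Y\to0.$$
Rescale the standard intertwining operator $\delta\nu^s\rtimes\pi^\flat\to\delta\nu^{-s}\rtimes\pi^\flat$ so that it is holomorphic and nonzero at $0$. By the claim, we may take its value at $0$ to be the identity. Compose it with $s\mapsto-s$. This gives an automorphism of $\mathcal E(\pi^\flat)$ that acts by $-1$ on the submodule and by $+1$ on the quotient. Hence $\mathcal E(\pi^\flat)$ splits.

Since $\delta\times u^k$ is irreducible, the rescaled intertwining operator gives an $s$-linear isomorphism $\tilde\delta\times u^k\simeq u^k\times\tilde\delta$. So $\mathcal E(u^k\rtimes\pi^\flat)$ splits, and so does its summand $\mathcal E(\pi)$.

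Suppose that $\pi^-\subset\delta\rtimes\pi$. The splitting gives a map $\tilde\delta\times A\rtimes\pi_0\to\pi^-$ that is nonzero on the multiples of $s$. By second adjunction, we get a map $f$ from $(\tilde\delta\times A)\otimes\pi_0$ to the opposite Jacquet module of $\pi^-$, with $f\circ s\ne0$.

By Lemma 2(c), $J(\pi^-)$ has only one term of height $N$ and degree $\deg A^-$. So the image of $f$ is irreducible, and the centre of the general linear group acts on it by scalars. On the source, a central uniformizer acts by $\alpha(1+\beta s)$ with $\alpha\beta\ne0$. This forces $f\circ s=0$, a contradiction.

**Step 3: the critical case.** Let $\Phi_N(Y)$ be the sum of the $X$ over all terms $\omega\otimes X$ of $J(Y)$ with $\omega$ generic and $h(\omega)=N$. This is additive in $Y$, and has nonnegative coefficients when $Y$ is a representation.

By (4), $J(\delta\rtimes\pi)$ contains $2(\delta\times A)\otimes\pi_0$. So $\pi_0$ occurs at least twice in $\Phi_N(\delta\rtimes\pi)$. By Step 1, it suffices to show that $\pi_0$ occurs at most once in $\Phi_N(\pi^+)$.

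Let $T$ be tempered, and let the $\Gamma_i$ be segments of nonzero exponent. A product of generic representations has exactly one generic composition factor. So Lemma 2(c) and (4) give
$$\Phi_N\Big(\prod_i\Gamma_i\rtimes T\Big)=\begin{cases}\Phi_0(T)&\text{if }\sum|h(\Gamma_i)|=N,\\0&\text{if }\sum|h(\Gamma_i)|<N,\end{cases}\qquad\Phi_0(\delta\rtimes T)=(\delta+2)\rtimes\Phi_0(T).$$
Here $2$ means twice the unit of the Grothendieck ring of the general linear groups.

Put $C=(\delta\otimes S_2)\nu^{1/2}$. Then $v=\Delta\times\delta-C$. Tadić's determinantal formula [Ta] gives
$$u=\Delta\times\delta\times\Delta^*-C\times\Delta^*-\Delta\times C^*+R.$$
Write $\delta=\rho S_a$. In units of $\deg\rho$, the sum $\sum|h|$ is $2a$ for each displayed product. For the products in $R$ it is $a-1$, $a+1$ or $0$, and the product with value $a+1$ is absent when $a=1$. Thus $R$ does not contribute, and
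$$\Phi_N(u^k\times v^\varepsilon\times A'\rtimes T)=\Phi_0\big((\delta-2)^k(\delta-1)^\varepsilon\rtimes T\big)=\delta^k(\delta+1)^\varepsilon\rtimes\Phi_0(T).\tag{5}$$

Write $\pi_0\subset\delta^k\rtimes T_0$. Since $\delta$ is critical, it has multiplicity $\varepsilon$ in the parameter of $T_0$.

If $\varepsilon=1$, take $T=T_0$. Comparing parameters by Lemma 2(a), we see that $\pi_0$ arises in (5) only from $\delta^k\rtimes T_0$. So it occurs once.

If $\varepsilon=0$, then $\delta\rtimes T_0$ has two summands. Take $T$ to be one with $\delta\rtimes\pi_0\subset\delta^k\rtimes T$. Only the constituents of $\Phi_0(T)$ with the same parameter as $T_0$ can contribute $\pi_0$ to (5). In $\Phi_0(\delta\rtimes T_0)$ these constituents add up to $2T_0$. Each of the two summands accounts for one copy, by adjunction. So again $\pi_0$ occurs once in (5).

In both cases, Lemma 1 shows that $\pi^+$ is a composition factor of $u^k\times v^\varepsilon\times A'\rtimes T$. This gives the required bound. ∎

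## 6. Proofs of Theorems B and A

By Corollary 6(b), $m(\pi,I(\sigma))\le m(\pi_0,\sigma_0)\le1$. For Theorem B we may therefore assume $m(\pi_0,\sigma_0)=1$. We must show that $m(\pi,I(\sigma))\ne0$ if and only if $\phi\preceq\phi'$.

### 6.1. Necessity

Assume $m(\pi,I(\sigma))\ne0$. Let $y\ge\frac32$, and let $\delta$ have multiplicity $t$ in $\phi_y$. By Corollary 6(c), we may pass to $\pi_{\le y}$ and $I(\sigma_{\le y-1/2})$. Lemma 3 applies because $\phi_y\le\phi_{y-1}$. Corollary 6(d) and Lemma 2(b) then give $t\delta\le\phi'_{y-1/2}$. This proves (S1).

Now replace $\pi$ by $\pi_{\le1}$ and put $\Sigma=I(\sigma_{\le1/2})$, so that $m(\pi,\Sigma)\ne0$. Let $\delta$ have multiplicities $t\ge1$ in $\phi_1$ and $t'$ in $\phi'_{1/2}$. The argument just given shows that
$$t(\delta+\delta^*)\le\phi_0\quad\Longrightarrow\quad t\le t'.\tag{6}$$
The hypothesis of (6) always holds if $\delta\ne\delta^*$.

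Suppose $\delta$ is self-dual and not critical. Propositions 5(a) and 9 give $m(\pi^+,\Sigma)\ne0$. The representation $\pi^+$ is of Arthur type, and $\delta$ is not critical for it. Repeating this step enlarges $\phi_0$ until (6) applies. So $t\le t'$.

Suppose $\delta$ is critical. Delete one segment $\delta\nu$, using Corollary 6(c). The result is of Arthur type, and $\delta$ is not critical for it. Hence $t-1\le t'$. This proves (S2).

Finally let $\delta\le\xi$, so that $t=t'+1$. We have $m(\delta\rtimes\pi,\Sigma)\ne0$. The non-critical case shows that $m(\pi^+,\Sigma)=0$. Hence $m(\pi^-,\Sigma)\ne0$. The representation $\pi^-$ is of Arthur type, and passing to it makes the change
$$(\phi_1,\ \phi_{1/2},\ \phi_0,\ \xi)\longmapsto(\phi_1-\delta,\ \phi_{1/2}+\delta\otimes S_2,\ \phi_0,\ \xi-\delta).\tag{7}$$
Do this for every summand of $\xi$. Corollary 6(c) with $y=\frac12$ and Proposition 8 then give (S3).

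### 6.2. Sufficiency

Let $P(y)$ be the statement $m(\pi_{\le y},I(\sigma_{\le y-1/2}))\ne0$. For $y\in\frac12\mathbb Z$ with $y\ge1$, we claim that
$$P(y-\tfrac12)\ \text{ and }\ \phi_y\le\phi'_{y-1/2}\quad\Longrightarrow\quad P(y).\tag{8}$$
Write $I(\sigma_{\le y-1/2})=\phi_y\nu^{y-1/2}\rtimes\Sigma'$. The module $\Sigma'$ is induced from $I(\sigma_{\le y-1})$ and some segments. So $m(\pi_{\le y-1/2},\Sigma')\ne0$ by Proposition 5(a). Also, $\pi_{\le y}$ is a quotient of $\phi_y\nu^y\rtimes\pi_{\le y-1/2}$. Proposition 5(b), with the roles exchanged, gives (8).

Assume $\phi\preceq\phi'$. By (S1) and (8), it suffices to prove $P(1)$. So assume $\pi=\pi_{\le1}$ and put $\Sigma=I(\sigma_{\le1/2})$. We use induction on the number of summands of $\xi$. If $\xi=0$, Proposition 8 gives $P(\frac12)$, and (8) gives $P(1)$.

Otherwise choose $\delta\le\xi$, with multiplicity $t$ in $\phi_1$ and $t-1$ in $\phi'_{1/2}$. The change (7) preserves (S1)–(S3). So $m(\pi^-,\Sigma)\ne0$ by induction. Since $\delta$ is critical, Proposition 9 gives $m(\delta\rtimes\pi,\Sigma)\ne0$.

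Suppose $m(\pi,\Sigma)=0$. By Proposition 5(a), $J(\Sigma)$ has a term $\omega\otimes X$ with $\omega\in\mathcal D(\delta)$ and $m(\pi,X)\ne0$. Lemma 2(b) forces $\omega=\delta\nu^{1/2}$. It also shows that $X$ has at most $t-2$ segments $\delta\nu^{1/2}$. But $m(\pi,I(X))\ne0$, so this contradicts the necessity of (S2). Theorem B is proved. ∎

### 6.3. Proof of Theorem A

If $m(\pi,\sigma)\ne0$, then $m(\pi,I(\sigma))$ and $m(I(\pi),\sigma)$ are nonzero. Theorem B gives both conditions, and $m(\pi_0,\sigma_0)=1$.

Conversely, assume both conditions and $m(\pi_0,\sigma_0)=1$. By Corollary 6(b), the pair of standard modules carries a unique Bessel functional up to scalar. By Theorem B, this functional factors through $\pi$ in the first variable. By Theorem B with the roles exchanged, it factors through $\sigma$ in the second variable. So $m(\pi,\sigma)=1$.

The remaining assertions follow from (T). Indeed, $\pi$ and $\pi_0$ have the same component-group character, and the recipe is unchanged when a summand $\tau+\tau^*$ is added to a parameter. ∎

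## 7. Proof of Theorem C

Let $E=F$, and let $\chi$ be a nontrivial quadratic character. Take
$$\psi=\mathbf 1\boxtimes[3]+(S_3+\chi+\chi S_3)\boxtimes[1],\qquad\psi'=S_2\boxtimes[3]+\chi S_2\boxtimes[1].$$
These are A-parameters for $\mathrm{SO}_{10}$, with trivial discriminant, and for $\mathrm{SO}_9$. We have $\phi_{1/2}=\phi'_{1/2}=0$ and
$$\phi_1=\mathbf 1,\qquad\phi_0=(\mathbf 1+\chi)\otimes(S_1+S_3),\qquad\phi'_1=S_2,\qquad\phi'_0=(\mathbf 1+\chi)\otimes S_2.$$
So $\phi\preceq\phi'$ holds with $\xi=\mathbf 1$, and $\phi'\preceq\phi$ holds with $\xi=S_2$. By Theorem A, there is a distinguished pair $(\pi,\sigma)$ in these L-packets. It lives on the split groups, because
$$\epsilon(\phi_0\otimes\phi'_0)=\epsilon(\phi_0\otimes S_2)^2=1.$$
It lies in the A-packets of $(\psi,\psi')$ by [Ar, Proposition 7.4.1].

Suppose that $(\pi,\sigma)$ also lies in the A-packets of a relevant pair $(\Psi,\Psi')$. Let $\Psi_1$ and $\Psi'_1$ be the parts on which the Weil group acts trivially. All members of an A-packet have the same infinitesimal parameter. So the restrictions of $\Psi_1$ and $\Psi_1'$ to the diagonal $\mathrm{SL}_2$ are $2S_3$ and $S_2+S_4$. In particular, $\Psi_1$ has two summands, each equal to $S_3\boxtimes[1]$ or $\mathbf 1\boxtimes[3]$.

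The Langlands classification gives $\sigma\hookrightarrow\nu^{-1/2}\times\nu^{-3/2}\rtimes\sigma_0$. We apply Mœglin's constraint on Jacquet modules of A-packets [Xu, Proposition 8.3]. For this embedding, it requires a summand $S_a\boxtimes[b]$ of $\Psi'_1$ with $b=a+1$. It also requires a summand, possibly the same one, with $b>a$ and $a+b\ge5$. Therefore
$$\Psi'_1=S_2\boxtimes[3]\qquad\text{or}\qquad\Psi'_1=\mathbf 1\boxtimes[2]+\mathbf 1\boxtimes[4].$$
In the first case, relevance requires $S_2\boxtimes[2]$ or $S_2\boxtimes[4]$ in $\Psi_1$, which is impossible.

In the second case, relevance forces $\Psi_1=2(\mathbf 1\boxtimes[3])$. Then $\pi$ is a summand of $u_3(\mathbf 1)\rtimes\pi'$ for some $\pi'$ [Ar, Proposition 2.4.3]. So $\pi$ is a quotient of $\nu\times\mathbf 1\times\nu^{-1}\rtimes\pi'$, and $J(\pi)$ has a term of degree $2$ and height $1$. Since $I(\pi)=\nu\rtimes\pi_0$, Lemma 2(c) gives a term of $J(\pi_0)$ of degree $1$ and height $0$. This contradicts Lemma 2(a), because $\phi_0$ is a discrete parameter. ∎

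## 8. Fourier–Jacobi models

Let $E\ne F$. Let $\mu$ be a character of $E^\times$ extending the quadratic character of $E/F$. For a skew-Hermitian space $Y$ of dimension $n$, let $\Omega_\mu$ be the Weil representation of $\mathrm U(Y)$ attached to $\mu$ and a fixed additive character.

**Theorem D.** *Let $\phi,\phi'$ be L-parameters of Arthur type for $\mathrm U(Y)$. Sum $\dim\operatorname{Hom}_{\mathrm U(Y)}(\sigma\otimes\Omega_\mu,\pi)$ over both spaces $Y$ of dimension $n$, and over all $\pi,\sigma$ with parameters $\phi,\phi'$. The sum is $1$ if $\phi\mu^{-1}\preceq\phi'$ and $\phi'\preceq\phi\mu^{-1}$. Otherwise it is $0$.*

*Proof.* We use the see-saw of [GI2] and [H]. Fix a splitting character $\chi_Y$ for $Y$. For Hermitian spaces of dimensions $n$ and $n+1$, use splitting characters $\eta$ and $\eta\mu$. There are infinitely many choices of $\eta$. Choose it so that no $\eta\nu^x$ with $x\in\mathbb R$ occurs in the infinitesimal parameter of $\phi'$ or of $\phi\mu^{-1}$.

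By [GI2, Theorems 4.1 and 4.4], $\sigma$ has a nonzero theta lift to a unique Hermitian space $W$ of dimension $n$, and $\pi$ has a nonzero lift to $V=W\oplus\langle1\rangle$. Up to the common twist $\eta^{-1}\chi_Y$, the parameters of $\theta(\sigma)$ and $\theta(\pi)$ are $\phi'$ and $\phi\mu^{-1}+\eta$.

In these ranks, a nonzero big theta lift is irreducible when the cuspidal support contains no real twist of the splitting character [CZ2, Theorem 6.1]. This applies to the lift of $\pi$ to $V$, and to the lift of $\theta(\sigma)$ back to $Y$. So the see-saw identity gives
$$\dim\operatorname{Hom}_{\mathrm U(Y)}(\sigma\otimes\Omega_\mu,\pi)=m(\theta(\pi),\theta(\sigma)).\tag{9}$$
These lifts are compatible with Langlands quotients and with tempered induction [GI1, Appendix C]. The extra summand $\eta$ does not affect (S1)–(S3). By Theorem A, (9) vanishes unless the stated conditions hold, and then it equals $m(\theta(\pi_0),\theta(\sigma_0))$.

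This last number is also the value of (9) for the tempered representations of $\mathrm U(Y)$ obtained by padding $\pi_0$ and $\sigma_0$. These values add up to $1$, by the tempered Fourier–Jacobi theorem of [GI2]. ∎

## References

[AG] H. Atobe, W. T. Gan, *On the local Langlands correspondence and Arthur conjecture for even orthogonal groups*, Represent. Theory 21 (2017).

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[BJ] D. Ban, C. Jantzen, *The Langlands classification for non-connected p-adic groups*, Israel J. Math. 126 (2001).

[BP] R. Beuzart-Plessis, *Endoscopie et conjecture locale raffinée de Gan–Gross–Prasad pour les groupes unitaires*, Compos. Math. 151 (2015).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS (2000).

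[BZ] I. N. Bernstein, A. V. Zelevinsky, *Induced representations of reductive p-adic groups I*, Ann. Sci. ÉNS 10 (1977).

[CCW] R. Chen, J. Q. Chong, C. Wang, *Non-tempered Gan–Gross–Prasad conjecture for classical groups: the Bessel case*, arXiv:2611.20494.

[Ch] R. Chen, *Ext-analogues of Gan–Gross–Prasad models vanish for tempered representations*, arXiv:2303.12619.

[Cha] K. Y. Chan, *Restriction for general linear groups: the local non-tempered Gan–Gross–Prasad conjecture (non-Archimedean case)*, J. reine angew. Math. 783 (2022).

[CZ1] R. Chen, J. Zou, *Local Langlands correspondence for even orthogonal groups via theta lifts*, Selecta Math. 27 (2021).

[CZ2] R. Chen, J. Zou, *Big Theta equals small theta generically*, arXiv:2309.06343.

[GGP1] W. T. Gan, B. H. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

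[GGP2] W. T. Gan, B. H. Gross, D. Prasad, *Branching laws for classical groups: the non-tempered case*, Compos. Math. 156 (2020).

[GI1] W. T. Gan, A. Ichino, *Formal degrees and local theta correspondence*, Invent. Math. 195 (2014).

[GI2] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).

[Gu] M. Gurevich, *On restriction of unitarizable representations of general linear groups and the non-generic local Gan–Gross–Prasad conjecture*, J. Eur. Math. Soc. 24 (2022).

[H] J. Haan, *The local Gan–Gross–Prasad conjecture for U(3)×U(2): the non-generic case*, arXiv preprint (January 2015).

[KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, arXiv:1409.3731.

[Mœ] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).

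[Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015).

[MT] C. Mœglin, M. Tadić, *Construction of discrete series for classical p-adic groups*, J. Amer. Math. Soc. 15 (2002).

[MW] C. Mœglin, J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général*, Astérisque 347 (2012).

[Ta] M. Tadić, *On characters of irreducible unitary representations of general linear groups*, Abh. Math. Sem. Univ. Hamburg 65 (1995).

[Wa] J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes spéciaux orthogonaux*, Astérisque 347 (2012).

[Xu] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).

[Ze] A. V. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. ÉNS 13 (1980).
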